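\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\allowdisplaybreaks

\begin{document}

\title[Nonclassical solutions of nonlocal equations]{Nonclassical solutions of fully nonlinear and nonlocal equations above the critical index}
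\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every order $\alpha\in(1,2)$ and in every dimension, including dimension one, translation invariant and uniformly elliptic nonlocal Isaacs equations with smooth kernels have viscosity solutions which fail to be classical at almost every point. Such solutions can evolve from trigonometric polynomials. We also obtain finite time blow-up for smooth nonlinearities, and singular solutions for stable kernels in dimensions $d\geq 8$.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the classical solvability of the fully nonlinear and nonlocal equation
\begin{equation}\label{eq}
\p_tu=Iu,\qquad u(0)=\varphi,
\end{equation}
and of its stationary version $Iu=0$. The operator $I$ has order $\alpha\in(0,2)$ and is built from
$$
L_Ku(x):=\int_{\R^d}\delta u(x,y)K(y)\dif y,\qquad \delta u(x,y):=u(x+y)+u(x-y)-2u(x).
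$$
We call a family of even kernels \emph{admissible} if there are positive constants $\lambda,\Lambda_0,\Lambda_1,\dots$ such that all its members satisfy
\begin{equation}\label{adm}
K(y)\geq\lambda|y|^{-d-\alpha},\qquad |\nabla^jK(y)|\leq\Lambda_j|y|^{-d-\alpha-j},\quad j=0,1,2,\dots
\end{equation}
With admissible kernels we form the \emph{Isaacs operators}
\begin{equation}\label{isaacs}
Iu=\inf_i\sup_jL_{K_{ij}}u,
\end{equation}
where the index sets are arbitrary, and the \emph{smooth operators}
\begin{equation}\label{smooth}
Iu=F(L_{K_1}u,\dots,L_{K_N}u),\qquad F\in C^\infty(\R^N),\quad F(0)=0,\quad 0<a_0\leq\p_jF\leq2.
\end{equation}

Caffarelli and Silvestre \cite{CS1} proved that viscosity solutions of $Iu=0$ belong to $C^{1,\eps}$ for some small $\eps>0$. Parabolic versions are due to Silvestre \cite{Si1} for $\alpha=1$ and to Chang Lara and D\'avila \cite{CD}; rough kernels are treated in \cite{Kr,Se1}. For $\alpha\leq1$ this regularity makes all the integrals $L_Ku$ converge, and no convexity of $I$ is needed. At the critical index $\alpha=1$, Zhang \cite{Zh} used Silvestre's estimate to construct global smooth solutions of
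$$
\p_tu=F(t,x,u,\nabla u,-(-\Delta)^{\frac{\alpha}{2}}u).
$$
He noted that for $\alpha\in(1,2)$ his argument would need a H\"older exponent larger than $\alpha-1$ for $\nabla u$. For the operators \eqref{isaacs} and \eqref{smooth}, such an exponent is available in the convex or concave case, by the nonlocal Evans--Krylov theorem \cite{CS2,Se2}. We refer to \cite{FR} for an account of the theory.

To our knowledge, it has not been decided whether solutions are classical when $\alpha\in(1,2)$ and $I$ is neither convex nor concave. The counterexamples in \cite{Se2} concern a different matter, the loss of $C^{\alpha+\eps}$ estimates caused by rough kernels together with rough exterior data. For second order equations, Nadirashvili and Vl\u{a}du\c{t} found nonclassical solutions in \cite{NV1}, and examples in dimension five were given in \cite{NTV,NV2}. Two positive results limit such examples: in the plane all solutions are classical \cite{Ni}, and in every dimension solutions are twice differentiable almost everywhere \cite{Tr} (see also \cite{ASS}). A nonlocal result of the second kind is Yu's $W^{\alpha,\eps}$ estimate \cite{Yu}, for the special kernels to which the Aleksandrov--Bakelman--Pucci estimate of Guillen and Schwab \cite{GS} applies. Recently Jiang and Xu \cite{JX} disproved the latter estimate for general linear operators with $x$-dependent kernels.

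Let us describe our approach. As in \cite{NV1}, and in \cite{Si2} for parabolic equations, we choose the solution first and the equation afterwards. Roughly speaking, a function $W$ solves some equation $IW=0$ if, for all pairs of points $x,\tilde x$, the positive and negative parts of
$$
y\mapsto\delta W(x,y)-\delta W(\tilde x,y)
$$
have comparable integrals against $|y|^{-d-\alpha}$. We verify this in dimension one for a Weierstrass function with variable weights,
$$
W(x)=\sum_{k=0}^\infty b^{-g(x)-g(bx)-\dots-g(b^{k-1}x)}\,\Phi(b^kx).
$$
(Functions of this type are familiar in fractal geometry, cf.\ \cite{Be}.) The periodic profile $\Phi$ has mean zero and very small support. When $b^kx$ and $b^k\tilde x$ avoid this support, the $k$th term contributes a function of $y$ with mean zero, which therefore takes both signs. On the support we make $g$ very large, so that the remaining scales cannot dominate. Since the support is small, the average of $g$, which determines the regularity of $W$ at almost every point, can still be close to $1$. As in \cite{JX}, it is important that the kernels may weight different jump lengths differently.

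Our main result shows that the critical index is the exact threshold for classical solvability, and that neither of the two positive second order results has an analogue above it.

\begin{theorem}\label{Main}
Let $d\geq1$, $\alpha\in(0,2)$ and $\beta\in(1,2)$. There is a periodic function $W\in C^1(\R^d)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item For almost every $x\in\R^d$,
\begin{equation}\label{rough}
\limsup_{y\to0}\frac{|\delta W(x,y)|}{|y|^\beta}=\infty.
\end{equation}
In particular, $W$ is not $C^{1,\beta-1}$ on any open set. If $\beta\leq\alpha$, then for almost every $x$,
\begin{equation}\label{wild}
\int_{\R^d}\frac{(\delta W(x,y))_+}{|y|^{d+\alpha}}\dif y=\int_{\R^d}\frac{(\delta W(x,y))_-}{|y|^{d+\alpha}}\dif y=\infty.
\end{equation}
\item There is an Isaacs operator $I$ such that $IW=0$ in a ball, in the viscosity sense.
\item Let $\chi\in C^\infty([0,1])$ be nonnegative with $\chi(0)=0$. There are an Isaacs operator $I$, a trigonometric polynomial $\varphi$ and $\eps>0$ such that
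$$
u(t,x)=e^{-t(-\Delta)^{\alpha/2}}\varphi(x)+\eps\chi(t)W(x)
$$
is a viscosity solution of \eqref{eq} in $(0,1)\times\R^d$.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Take $1<\beta\leq\alpha$, and let $\chi$ vanish exactly on $[0,\frac12]$. The solution in (iii) is real analytic up to time $\frac12$. At every later time and at almost every point, none of the integrals $L_{K_{ij}}u$ in its equation exists as a Lebesgue integral. For every $\alpha\in(0,2)$, the theorem also shows that the exponent in the $C^{1,\eps}$ estimate has no lower bound independent of the constants in \eqref{adm}, even outside a null set.
\end{remark}

Singularities also form when the nonlinearity is smooth and involves only finitely many linear operators.

\begin{theorem}\label{Blow}
Let $d\geq1$ and $1<\beta<\alpha<2$. There are a smooth operator \eqref{smooth}, a trigonometric polynomial $\varphi$, and a viscosity solution $u\in C^1([0,1]\times\R^d)$ of \eqref{eq}, periodic in $x$, such that $u$ is $C^\infty$ outside the set $\{t\geq\frac12,\ x_1\in\Z\}$, while on this set
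$$
\limsup_{y\to0}|y|^{-\beta}|\delta u(t,x,y)|>0.
$$
\end{theorem}

The kernels in these two theorems are not homogeneous. For $d=1$ this is unavoidable, since an even kernel homogeneous of degree $-1-\alpha$ gives a multiple of the fractional Laplacian. In higher dimensions we obtain explicit singular solutions for homogeneous, that is stable, kernels. They come from one of Cartan's cubics, which were introduced into the second order problem in \cite{NTV,NV2}; see \cite{Ch} for a treatment of second order examples by traceless matrices.

\begin{theorem}\label{Stable}
Let $d\geq8$ and $1<\beta<\alpha<2$. Write $x=(X,x')\in\R^8\times\R^{d-8}$, and identify $\R^8$ with the traceless Hermitian $3\times3$ matrices, with $|X|^2=\tr X^2$. There is a smooth operator \eqref{smooth}, whose kernels are homogeneous of degree $-d-\alpha$, such that
$$
u(x)=|X|^{\beta-3}\tr X^3
$$
is a viscosity solution of $Iu=0$ in the unit ball.
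\end{theorem}

In all three theorems the constants in \eqref{adm} and \eqref{smooth}, including $N$, depend on $\alpha$ and $\beta$. We do not claim global bounds for the higher derivatives of $F$. The case of stable kernels in dimensions $2\leq d\leq7$ is not settled here.

Section 2 contains the lemmas which produce an equation from a two-point inequality. In Section 3 we construct $W$ and establish this inequality for it. Theorems \ref{Main}, \ref{Blow} and \ref{Stable} are proved in Sections 4, 5 and 6. The proofs use none of the results quoted above.

\section{Preliminaries}

We write $z=(t,x)$, and $\delta u(z,y)$ for the second difference in $x$. Stationary solutions are regarded as functions independent of $t$. Every solution below is $C^1$, and is either bounded or $O(1+|x|^\beta)$ with $\beta<\alpha$.

Recall that $u$ is a viscosity subsolution of $\p_tu=Iu$ in an open set $\Omega$ if the following holds. Whenever $v$ is $C^2$ in a bounded neighborhood $U$ of $z\in\Omega$, $v\geq u$ in $U$, and $v=u$ at $z$ and outside $U$, one has $\p_tv(z)\leq Iv(z)$. Supersolutions are defined by reversing both inequalities, and a solution is both. We call $z$ a \emph{contact point} of $u$ if such a $v$ exists, from above or from below. We call $z$ \emph{regular} if $\int|\delta u(z,y)||y|^{-d-\alpha}\dif y<\infty$, and \emph{wild} if the positive and negative parts of this integral are both infinite. At a contact point, $\delta u(z,y)\leq C|y|^2$ or $\delta u(z,y)\geq-C|y|^2$ for small $y$. Hence a wild point is never a contact point.

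\begin{lemma}\label{visc}
Let $I$ be an operator \eqref{isaacs} or \eqref{smooth} on $\R^n$. Suppose that every contact point $z\in\Omega$ of $u$ is regular and satisfies $\p_tu(z)=Iu(z)$. Then $u$ is a viscosity solution in $\Omega$. Moreover, for $d>n$, the function $u$, extended to be independent of the last $d-n$ variables, is a viscosity solution in $\Omega\times\R^{d-n}$ for an operator of the same type on $\R^d$. Homogeneity of the kernels is preserved.
\end{lemma}

\begin{proof}
If $v$ touches $u$ from above at $z$, then $\p_tv(z)=\p_tu(z)=Iu(z)\leq Iv(z)$ by monotonicity. The other case is symmetric. For $d>n$, take an even nonnegative $\psi\in C_c^\infty(\R^{d-n})$ with integral one, and replace each kernel $K$ by
$$
\bar K(y,y'):=\lambda'|(y,y')|^{-d-\alpha}+\big(K(y)-\lambda|y|^{-n-\alpha}\big)|y|^{n-d}\psi(y'/|y|).
$$
Here $\lambda'>0$ is chosen so that the $y'$-integral of the first term is $\lambda|y|^{-n-\alpha}$. The new family is admissible and $\int\bar K(y,y')\dif y'=K(y)$. Contact points of the extension project to contact points of $u$, so the hypothesis is inherited by Fubini's theorem.
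\end{proof}

Except in Lemma \ref{extF} and Section 6, we may therefore work in dimension one. A \emph{weight} is a function $a\in C^\infty(0,\infty)$. A set of weights is \emph{bounded} if, for each $j\geq0$, the functions $y^ja^{(j)}(y)$ are uniformly bounded. Put
$$
\pair{D}{a}:=\int_0^\infty D(y)a(y)y^{-1-\alpha}\dif y,\qquad \|D\|:=\pair{|D|}{1}.
$$
Then $\pair{\delta u(z,\cdot)}{a}=L_Ku(z)$ for $K(y)=\frac12a(|y|)|y|^{-1-\alpha}$. A bounded set of weights with a positive lower bound gives an admissible family. For points $z,\tilde z$ and numbers $s,\tilde s\geq0$, we set
$$
D^u(y):=s\,\delta u(z,y)-\tilde s\,\delta u(\tilde z,y).
$$
The next two lemmas are nonlocal forms of the extension principle of \cite{NV1}.

\begin{lemma}\label{extI}
Let $Z$ be a nonempty set of regular points of $u$, and let $\cA$ be a bounded set of weights with a positive lower bound. Suppose that for all $z,\tilde z\in Z$ and $s,\tilde s\geq0$ there is $a\in\cA$ with
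\begin{equation}\label{twoI}
\pair{D^u}{a}\geq s\,\p_tu(z)-\tilde s\,\p_tu(\tilde z).
\end{equation}
Then $\p_tu=Iu$ on $Z$ for some Isaacs operator $I$.
\end{lemma}

\begin{proof}
Enlarge $\cA$ to the set of all weights obeying the same bounds. This set is convex, and compact in $C^\infty_{\rm loc}(0,\infty)$. By dominated convergence, the affine functions $l_z(a):=\pair{\delta u(z,\cdot)}{a}-\p_tu(z)$ are continuous on it. For $z,\tilde z\in Z$, the compact convex set $\{(l_z(a),-l_{\tilde z}(a)):a\in\cA\}$ meets $[0,\infty)^2$. Indeed, otherwise separation gives $s,\tilde s\geq0$ with $sl_z-\tilde sl_{\tilde z}<0$ on $\cA$, contrary to \eqref{twoI}. Hence $\cA_{\tilde z}:=\{a\in\cA:l_{\tilde z}(a)\leq0\}$ is nonempty and $\sup_{\cA_{\tilde z}}l_z\geq0$, with equality for $\tilde z=z$. The required operator is
$$
Iv(x):=\inf_{\tilde z\in Z}\sup_{a\in\cA_{\tilde z}}\pair{\delta v(x,\cdot)}{a}.
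$$
By repeating kernels, the inner index set can be made independent of $\tilde z$.
\end{proof}

\begin{lemma}\label{extF}
Let $Z$ be a relatively open subset of a compact Riemannian manifold with boundary. Let $f:Z\to\R$ and $q:Z\to\R^N$ be smooth, with $q$ proper. Suppose that for some $c\in(0,1)$ and all $z,\tilde z\in Z$,
\begin{equation}\label{twoF}
\max_j\big(q_j(z)-q_j(\tilde z)\big)-\big(f(z)-f(\tilde z)\big)\geq c\big(\operatorname{dist}(z,\tilde z)+|q(z)-q(\tilde z)|\big).
\end{equation}
Then $f=F\circ q$ for some $F\in C^\infty(\R^N)$ with $a_0\leq\p_jF\leq2$, where $a_0:=c/(4N)$.
\end{lemma}

\begin{proof}
Adding \eqref{twoF} to the same inequality with the points exchanged gives $|q(z)-q(\tilde z)|\geq c\operatorname{dist}(z,\tilde z)$. So $q$ is an embedding with closed image $\Sigma$. Let
$$
\cC:=\Big\{p\in\R^N:\sum_jp_j=1,\ p_j\geq2a_0\Big\},\qquad h(v):=\max_{p\in\cC}p\cdot v.
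$$
Since $h(v)\geq\max_jv_j-c|v|$, we have $f(z)-f(\tilde z)\leq h(q(z)-q(\tilde z))$. As $h$ is sublinear, the function
$$
F_0(v):=\inf_{z\in Z}\big[f(z)+h(v-q(z))\big]
$$
is finite, $F_0\circ q=f$, and $F_0(v)-F_0(\tilde v)\leq h(v-\tilde v)$. Thus $\nabla F_0\in\cC$ almost everywhere.

We claim that every $v_0\in\R^N$ has a neighborhood $U$ such that, for each $\eps>0$, there is $G\in C^\infty(U)$ with
\begin{equation}\label{local}
G=F_0\ \text{ on }\Sigma\cap U,\qquad |G-F_0|\leq3\eps,\qquad \operatorname{dist}(\nabla G,\cC)\leq a_0/2.
\end{equation}
Let $F_1$ be a mollification of $F_0$ with $|F_1-F_0|\leq\eps$; then $\nabla F_1\in\cC$. If $v_0\notin\Sigma$, take $U$ disjoint from $\Sigma$ and $G=F_1$. If $v_0=q(z)$, then $df\leq h\circ dq$ on $T_zZ$, and the Hahn--Banach theorem gives $p\in\cC$ with $df=p\cdot dq$ at $z$. Hence $f\circ q^{-1}$ has a smooth local extension $G_0$ with $\nabla G_0(v_0)=p$. Choose $U$ so that $|\nabla G_0-p|\leq a_0/2$ in $U$. Take a smooth $\theta:\R\to[-2\eps,2\eps]$ with $0\leq\theta'\leq1$ and $\theta(r)=r$ for $|r|\leq\eps$. Then $G:=F_1+\theta(G_0-F_1)$ satisfies \eqref{local}, because $\nabla G$ is a convex combination of $\nabla F_1$ and $\nabla G_0$.

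Finally, let $(\psi_i)$ be a locally finite smooth partition of unity, each $\psi_i$ compactly supported in one of these neighborhoods. Choose $G_i$ as in \eqref{local}, with $\sum_i3\eps_i\|\nabla\psi_i\|_\infty\leq a_0/2$. Then $F:=\sum_i\psi_iG_i$ equals $F_0$ on $\Sigma$, and
$$
\nabla F=\sum_i\psi_i\nabla G_i+\sum_i(G_i-F_0)\nabla\psi_i
$$
lies within distance $a_0$ of $\cC$.
\end{proof}

We next construct the initial datum. Let $\T=\R/\Z$, let $|x|_\T$ be the distance from $x$ to $\Z$, and let $Q:=[0,1]\times\T$. For $z,\tilde z\in Q$ and $s,\tilde s\geq0$, put
$$
\varrho:=|s-\tilde s|+\max(s,\tilde s)\big(|t-\tilde t|+|x-\tilde x|_\T\big).
$$
Define $\varphi_1(x):=\sin2\pi x$, $\varphi_k(x):=\cos2\pi kx$ for $k\geq2$, and
$$
\mu_k:=(2\pi k)^\alpha,\qquad d_k:=se^{-\mu_kt}\varphi_k(x)-\tilde se^{-\mu_k\tilde t}\varphi_k(\tilde x).
$$

\begin{lemma}\label{modes}
There are $n_0\geq1$ and $c>0$ such that $\max_{k\leq n_0}|d_k|\geq c\varrho$ for all $z,\tilde z\in Q$ and $s,\tilde s\geq0$.
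\end{lemma}

\begin{proof}
We may assume $s=1\geq\tilde s$. If the lemma fails, there is a sequence of data with $\varrho>0$ and $d_k/\varrho\to0$ for every $k$. Pass to a convergent subsequence, with limit $(z,\tilde z,\tilde s)$. By Dirichlet's approximation theorem, there are integers $k_j\to\infty$ with $|k_jx|_\T+|k_j\tilde x|_\T\to0$.

At the limit all $d_k$ vanish. Taking $k=k_j$ gives $\tilde se^{\mu_{k_j}(t-\tilde t)}\to1$, so $t=\tilde t$ and $\tilde s=1$. Taking $k=k_j+1$ and $k=1$ then gives $x=\tilde x$ in $\T$. Hence $\varrho\to0$ along the sequence. Along a further subsequence, $(1-\tilde s,z-\tilde z)/\varrho$ tends to a vector $(\dot s,\dot t,\dot x)\neq0$, and
\begin{equation}\label{imm}
(\dot s-\mu_k\dot t)\varphi_k(x)+\dot x\varphi_k'(x)=0\quad\text{for all }k\geq1.
\end{equation}
For $k\geq2$ this implies $(\dot s-\mu_k\dot t)\cos^22\pi kx=\pi k\dot x\sin4\pi kx$. The left side does not change sign for large $k$, so the choices $k=k_j\pm1$ show that $\dot x\sin4\pi x=0$. If $\cos2\pi x=0$, then \eqref{imm} with $k=3$ gives $\dot x=0$. In every case, therefore, $\dot x\sin2\pi x=0$, and so $\dot x\varphi_k'(x)=0$ for all $k\geq2$. Now $k=k_j$ gives $\dot s=\dot t=0$, and $k=1$ gives $\dot x\cos2\pi x=0$. Thus $\dot x=0$ as well, a contradiction.
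\end{proof}

From now on,
$$
\varphi:=\sum_{k=1}^{n_0}\varphi_k,\qquad u_0(t,x):=e^{-t(-\Delta)^{\alpha/2}}\varphi(x)=\sum_{k=1}^{n_0}e^{-\mu_kt}\varphi_k(x).
$$
The following lemma allows us to add a singular function to $u_0$.

\begin{lemma}\label{glue}
Let $w\in C^1(Q)$ with $\p_tw$ Lipschitz, let $\cB$ be a bounded set of nonnegative weights, and let $C_0\geq0$. There are $\eps,c>0$ and a bounded set $\cA$ of weights with a positive lower bound, finite if $\cB$ is finite, such that the following holds for $u:=u_0+\eps w$. If $z,\tilde z$ are regular points of $w$, $s,\tilde s\geq0$, and
\begin{equation}\label{gluein}
\pair{D^w}{a}\geq\|D^w\|-C_0\varrho\quad\text{for some }a\in\cB,
\end{equation}
then
\begin{equation}\label{glueout}
\pair{D^u}{\hat a}-\big(s\,\p_tu(z)-\tilde s\,\p_tu(\tilde z)\big)\geq c\big(\varrho+\|D^u\|\big)\quad\text{for some }\hat a\in\cA.
\end{equation}
\end{lemma}

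\begin{proof}
Let $c_\alpha>0$ be the constant weight of $-(-\Delta)^{\alpha/2}$, so that $\pair{D^{u_0}}{c_\alpha}=s\,\p_tu_0(z)-\tilde s\,\p_tu_0(\tilde z)$. We have
$$
D^{u_0}(y)=2\sum_{k=1}^{n_0}d_k(\cos2\pi ky-1),\qquad |D^{u_0}(y)|\leq C\varrho\min(y^2,1).
$$
The functions $\cos2\pi ky-1$ are linearly independent on $(1,2)$. So there are $a_k\in C_c^\infty(1,2)$ with $|a_k|\leq c_\alpha/2$ such that $\pair{D^{u_0}}{a_k}$ is a fixed positive multiple of $d_k$. By Lemma \ref{modes}, there is $c_1>0$ such that, for any data, some $a_*\in\{\pm a_1,\dots,\pm a_{n_0}\}$ satisfies $\pair{D^{u_0}}{a_*}\geq3c_1\varrho$.

Take $\theta\in C_c^\infty([0,\infty))$ with $0\leq\theta\leq1$ and $\theta=1$ near $0$. Since $\alpha<2$, we can choose its support so small that $(2c_\alpha+1)|\pair{D^{u_0}}{\theta a}|\leq c_1\varrho$ for all data and all $a\in\cB$. Let $\cA$ consist of the weights
$$
\hat a:=c_\alpha+a_*+(2c_\alpha+1)\theta a\geq c_\alpha/2,\qquad a_*\in\{\pm a_1,\dots,\pm a_{n_0}\},\quad a\in\cB.
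$$
As $w$ and $\p_tw$ are Lipschitz, $|D^w|+|s\,\p_tw(z)-\tilde s\,\p_tw(\tilde z)|\leq C\varrho$. Hence \eqref{gluein} gives $\pair{D^w}{\theta a}\geq\|D^w\|-C\varrho$, and then $\pair{D^w}{\hat a}\geq\|D^w\|-C\varrho$. With $a_*$ as above, the left side of \eqref{glueout} is at least $2c_1\varrho+\eps\|D^w\|-C\eps\varrho$, where $C$ is independent of $\eps$. Choose $\eps=c_1/C$ and use $\|D^u\|\leq C\varrho+\eps\|D^w\|$.
\end{proof}

\section{Two-point estimate for a weighted Weierstrass function}

Let $\alpha\in(0,2)$ and $\beta\in(1,2)$. Fix $\gamma\in(1,\beta)$ and set
$$
\eta:=\frac{2-\alpha}{3},\qquad N_0:=\lceil2+2/\eta\rceil,\qquad N_1:=N_0(N_0+1),\qquad M:=3N_1+3.
$$
Choose $p\in(0,\frac1{10})$ with $\gamma+6pM<\beta$. Let $g\in C^\infty(\T)$ satisfy $\gamma\leq g\leq M$, with $g=M$ on $\{|\xi|_\T\leq2p\}$ and $g=\gamma$ on $\{|\xi|_\T\geq3p\}$. Then
\begin{equation}\label{meang}
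\int_\T g<\beta.
\end{equation}
Let $\Phi\in C^\infty(\T)$ be real, supported in $\{|\xi|_\T<p\}$, and have the same Fourier coefficients as $\varphi$ at all frequencies $|k|\leq n_0$. Such a function exists because these trigonometric functions are linearly independent on every arc. In particular, $\int_\T\Phi=0$.

For a large integer $b$, define
$$
m_k(x):=b^{-\sum_{j<k}g(b^jx)},\qquad W(x):=\sum_{k=0}^\infty m_k(x)\Phi(b^kx),
$$
where all indices start from $0$, so that $m_0=1$. All statements in this section hold for sufficiently large $b$. The constants $C,c,c_0,\ell$ are independent of $b$, while $C_b$ may depend on it.

Since $m_k\leq b^{-k\gamma}$ and $|m_k'|\leq Cb^{k-1}(\log b)\,m_k\leq b^km_k$, we have $W\in C^1(\T)$ and
\begin{equation}\label{C1}
\|W-\Phi\|_{C^1}\leq Cb^{1-\gamma}.
\end{equation}
Since $m_{n+k}(x)=m_n(x)m_k(b^nx)$, we also have, for every $n$,
\begin{equation}\label{self}
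W(x)=\sum_{k<n}m_k(x)\Phi(b^kx)+m_n(x)W(b^nx).
\end{equation}

Fix $x,\tilde x\in\T$ and $s,\tilde s\geq0$; no constant will depend on them. Write $D:=s\,\delta W(x,\cdot)-\tilde s\,\delta W(\tilde x,\cdot)$. For each \emph{level} $k\geq0$, put
\begin{gather*}
\xi_k:=b^kx,\qquad \tilde\xi_k:=b^k\tilde x,\qquad A_k:=sm_k(x),\qquad \tilde A_k:=\tilde sm_k(\tilde x),\\
\bar A_k:=\max(A_k,\tilde A_k),\qquad h_k:=|\xi_k-\tilde\xi_k|_\T,\qquad e_k:=|A_k-\tilde A_k|+\bar A_kh_k,\qquad \sigma_k:=b^{k\alpha}e_k.
\end{gather*}
At the scale $y=b^{-k}\tau$, we shall compare $D$ with the $1$-periodic function
$$
f_k(\tau):=A_k\,\delta\Phi(\xi_k,\tau)-\tilde A_k\,\delta\Phi(\tilde\xi_k,\tau).
$$
For $1\leq l\leq n_0$, we have $\int_0^1f_k(\tau)\cos2\pi l\tau\dif\tau=A_k\varphi_l(\xi_k)-\tilde A_k\varphi_l(\tilde\xi_k)$. Lemma \ref{modes} with $t=\tilde t=0$ therefore gives $c_0>0$ such that
\begin{equation}\label{fk}
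\int_0^1|f_k|\geq8c_0e_k.
\end{equation}
Moreover,
\begin{equation}\label{fk2}
\|f_k\|_{C^1}\leq Ce_k,\qquad \int_0^1f_k=-2\big(A_k\Phi(\xi_k)-\tilde A_k\Phi(\tilde\xi_k)\big).
\end{equation}
We call the level $k$ \emph{free} if
$$
|A_k\Phi(\xi_k)-\tilde A_k\Phi(\tilde\xi_k)|\leq c_0e_k.
$$
For a free level, \eqref{fk} and \eqref{fk2} give $\int_0^1(f_k)_+\geq3c_0e_k$. By the $C^1$ bound, there is then an interval $J_k\subset[1,2]$, of a fixed length $\ell>0$, such that
\begin{equation}\label{Jk}
f_k\geq2c_0e_k\quad\text{on }J_k.
\end{equation}

\begin{lemma}\label{expand}
For all $n\geq0$ and $|\tau|\leq2$,
\begin{equation}\label{exp}
|D(b^{-n}\tau)-f_n(\tau)|\leq Cb^{1-\gamma}e_n+C\sum_{j<n}(n-j)b^{-2(n-j)}e_j.
\end{equation}
\end{lemma}

\begin{proof}
Norms of functions of $\tau$ are taken on $[-2,2]$. Let $E_k(\tau):=m_k(x+b^{-k}\tau)/m_k(x)$, and define $\tilde E_k$ in the same way from $\tilde x$. From
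$$
\log E_k(\tau)=-\log b\sum_{j<k}\big[g(\xi_j+b^{j-k}\tau)-g(\xi_j)\big]
$$
we obtain
$$
\|E_k-1\|_{C^2}\leq C\frac{\log b}{b}\leq Cb^{1-\gamma},\qquad \|E_k-\tilde E_k\|_{C^2}\leq C\log b\sum_{j<k}b^{j-k}h_j.
$$
Since $\bar A_k\leq b^{-\gamma(k-j)}\bar A_j$ and $\gamma>1$, it follows that
$$
\bar A_k\|E_k-\tilde E_k\|_{C^2}\leq CR_k,\qquad R_k:=\sum_{j<k}b^{-2(k-j)}e_j.
$$
For a periodic function $G$, set
\begin{align*}
S_k[G]&:=A_kG(\xi_k+\cdot)-\tilde A_kG(\tilde\xi_k+\cdot),\\
T_k[G]&:=A_kE_kG(\xi_k+\cdot)-\tilde A_k\tilde E_kG(\tilde\xi_k+\cdot)=E_kS_k[G]+\tilde A_k(E_k-\tilde E_k)G(\tilde\xi_k+\cdot).
\end{align*}
Clearly $\|S_k[G]\|_{C^i}\leq C\|G\|_{C^{i+1}}e_k$ for $i\leq2$. Together with \eqref{C1}, this gives
$$
\|T_k[\Phi]\|_{C^2}\leq C(e_k+R_k),\qquad \|T_n[W]-S_n[\Phi]\|_\infty\leq Cb^{1-\gamma}e_n+CR_n.
$$
By \eqref{self},
$$
sW(x+b^{-n}\tau)-\tilde sW(\tilde x+b^{-n}\tau)=\sum_{k<n}T_k[\Phi](b^{k-n}\tau)+T_n[W](\tau).
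$$
Take second differences centered at $\tau=0$. The left side gives $D(b^{-n}\tau)$, and $S_n[\Phi]$ gives $f_n(\tau)$. By Taylor's formula, the sum over $k<n$ contributes at most
$$
C\sum_{k<n}b^{-2(n-k)}(e_k+R_k)=C\sum_{j<n}(n-j)b^{-2(n-j)}e_j.
$$
This proves \eqref{exp}.
\end{proof}

The purpose of the large value $M$ is that two levels which are not free force a very large drop of $e_k$.

\begin{lemma}\label{drop}
The sequence $(e_k)$ is nonincreasing. If $k<l$ and neither $k$ nor $l$ is free, then $e_{l+1}\leq b^{2-M}e_k$.
\end{lemma}

\begin{proof}
We have $A_{k+1}=b^{-g(\xi_k)}A_k$, $\tilde A_{k+1}=b^{-g(\tilde\xi_k)}\tilde A_k$ and $h_{k+1}\leq bh_k$. Suppose that $g\geq\theta$ on a shortest arc from $\xi_k$ to $\tilde\xi_k$. Then
\begin{equation}\label{step}
e_{k+1}\leq b^{-\theta}|A_k-\tilde A_k|+(C\log b+b)b^{-\theta}\bar A_kh_k\leq2b^{1-\theta}e_k.
\end{equation}
The choice $\theta=\gamma$ proves the first assertion.

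Now suppose that $k<l$ are not free. Then $\Phi(\xi_k)\neq0$ or $\Phi(\tilde\xi_k)\neq0$, and by symmetry we assume the latter. If $h_k\leq p$, we may take $\theta=M$ in \eqref{step}, and the assertion follows. If $h_k>p$, then $\bar A_k\leq e_k/p$, and so
$$
\tilde A_{l+1}\leq\tilde A_l\leq\tilde A_{k+1}\leq b^{-M}e_k/p.
$$
If $\Phi(\xi_l)\neq0$, then also $A_{l+1}=b^{-M}A_l\leq b^{-M}e_k/p$, and hence $e_{l+1}\leq2\bar A_{l+1}\leq Cb^{-M}e_k$. If $\Phi(\xi_l)=0$, then $c_0e_l<\|\Phi\|_\infty\tilde A_l$, because $l$ is not free. Again $e_{l+1}\leq Cb^{-M}e_k$.
\end{proof}

Let $r:=b^{-\eta}$. For $i=1,2$, we call $n$ an \emph{$i$-peak} if
$$
\sigma_k\leq r^{-i(n-k)}\sigma_n\quad\text{for all }k\leq n.
$$
Let $\cF$ be the set of free $2$-peaks. At these levels the error in \eqref{exp} will be negligible, and the next lemma shows that they control all the others.

\begin{lemma}\label{peaks}
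We have $\sum_{n\geq0}\sigma_n\leq C_b\big(\sigma_0+\sum_{n\in\cF}\sigma_n\big)$, where the sums may be infinite.
\end{lemma}

\begin{proof}
By Lemma \ref{drop}, $\sigma_{k+1}\leq b^2\sigma_k$. For every $j$, a maximizer $k$ of $r^{-ik}\sigma_k$ over $\{0,\dots,j\}$ is an $i$-peak and satisfies $\sigma_j\leq r^{i(j-k)}\sigma_k$. With $i=1$, this shows that $\sum_j\sigma_j$ is at most $(1-r)^{-1}$ times the sum of $\sigma_n$ over the $1$-peaks. The $1$-peaks $n\leq N_1$ contribute at most $C_b\sigma_0$.

Let $n>N_1$ be a $1$-peak with $\sigma_n>0$. For $0\leq j<n$, let $k\leq j$ be a $2$-peak chosen as above. Then
$$
b^{-2(n-j)}\sigma_n\leq\sigma_j\leq r^{2(j-k)}\sigma_k\leq r^{2(j-k)-(n-k)}\sigma_n.
$$
Since $2(j-k)-(n-k)=(n-k)-2(n-j)$, we get $n-k\leq N_0(n-j)$. Apply this with $j=n-1$ to obtain a $2$-peak $k_1$, and then with $j=k_1-1$ to obtain a $2$-peak $k_2$. They satisfy $n-N_1\leq k_2<k_1<n$. If neither were free, Lemma \ref{drop} would give $e_n\leq b^{2-M}e_{k_2}$, and therefore
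$$
\sigma_n\leq b^{2N_1+2-M}\sigma_{k_2}\leq b^{2N_1+2-M}r^{-N_1}\sigma_n\leq b^{-1}\sigma_n,
$$
which is absurd. So some $k\in\cF$ lies in $[n-N_1,n)$, and $\sigma_n\leq b^{2N_1}\sigma_k$. Each $k$ is used for at most $N_1$ values of $n$.
\end{proof}

We can now prove the two-point estimate.

\begin{proposition}\label{key}
There is a bounded set $\cB$ of nonnegative weights with the following property. For all $x,\tilde x\in\T$ and $s,\tilde s\geq0$, there is $a\in\cB$ such that $aD\geq0$ on $(0,\infty)$ and
\begin{equation}\label{keyest}
\|D\|\leq\pair{D}{a}+C_be_0,
\end{equation}
where both sides may be infinite. If $\Phi(x)=\Phi(\tilde x)=0$, the term $C_be_0$ can be omitted.
\end{proposition}

\begin{proof}
Since $r^3=b^{\alpha-2}$, estimate \eqref{exp} reads
\begin{equation}\label{exp2}
b^{n\alpha}|D(b^{-n}\tau)-f_n(\tau)|\leq Cb^{1-\gamma}\sigma_n+C\sum_{j<n}(n-j)r^{3(n-j)}\sigma_j.
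\end{equation}
We use this and \eqref{fk2} for $y\in[b^{-n-1},b^{-n}]$, and the bound $|D|\leq Ce_0$ for $y\geq1$. Summing over $n$ and applying Lemma \ref{peaks}, we obtain
\begin{equation}\label{upper}
\|D\|\leq C_b\sum_{n\geq0}\sigma_n\leq C_b\Big(e_0+\sum_{n\in\cF}\sigma_n\Big).
\end{equation}
For $n\in\cF$, the right side of \eqref{exp2} is at most $C\big(b^{1-\gamma}+\sum_{i\geq1}ir^i\big)\sigma_n\leq c_0\sigma_n$. By \eqref{Jk},
$$
D\geq c_0e_n\quad\text{on }b^{-n}J_n,\qquad n\in\cF.
$$
Fix a nonnegative $\omega\in C_c^\infty(0,\ell)$, $\omega\not\equiv0$. Let $\tau_n$ be the left endpoint of $J_n$, and put
$$
a(y):=\Gamma\sum_{n\in\cF}\omega(b^ny-\tau_n).
$$
The terms are supported in the disjoint intervals $b^{-n}J_n\subset b^{-n}[1,2]$. So for fixed $\Gamma>0$, all weights of this form make up a bounded set. We have $aD\geq0$ and $\pair{D}{a}\geq c\,\Gamma\sum_{n\in\cF}\sigma_n$. By \eqref{upper}, a sufficiently large $\Gamma$, depending on $b$, gives \eqref{keyest}. If $\Phi(x)=\Phi(\tilde x)=0$, then $0\in\cF$, and $e_0=\sigma_0$ is itself a term of the sum over $\cF$.
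\end{proof}

\section{Isaacs equations: Proof of Theorem \ref{Main}}

Let $W$ be the function of Section 3, with $b$ fixed and large. It suffices to consider $d=1$. For $d>1$ we take $W(x_1)$, and use Tonelli's theorem for (i) and Lemma \ref{visc} for (ii) and (iii).

{\bf (Step 1)}. Apply Proposition \ref{key} with $(s,\tilde s)=(1,0)$ and with $(s,\tilde s)=(0,1)$. Since $\pair{D}{a}\leq C_b\|D_+\|$, we see that \emph{every point is either regular or wild for $W$}.

{\bf (Step 2)}. We prove (i). Take $\tilde x=x$, $s=1$ and $\tilde s=0$, so that $D=\delta W(x,\cdot)$ and $e_n=m_n(x)$. The map $x\mapsto bx$ is ergodic for Lebesgue measure on $\T$. By Birkhoff's theorem and \eqref{meang},
$$
b^{n\beta}e_n\to\infty\quad\text{for almost every }x.
$$
For such an $x$, there are infinitely many $n$ with $b^{j\beta}e_j\leq b^{n\beta}e_n$ for all $j<n$. For these $n$, \eqref{fk} and \eqref{exp} give
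$$
\int_1^2|\delta W(x,b^{-n}\tau)|\dif\tau\geq\Big(8c_0-Cb^{1-\gamma}-C\sum_{i\geq1}ib^{-(2-\beta)i}\Big)e_n\geq c_0e_n,
$$
provided $b$ is large, independently of $x$. This proves \eqref{rough}. It also shows that $\|\delta W(x,\cdot)\|\geq cb^{n\alpha}e_n$ for these $n$. If $\beta\leq\alpha$, then $x$ is not regular, and \eqref{wild} follows from Step 1.

{\bf (Step 3)}. We prove (ii). Let $Z$ be the set of regular points of $W$ in $(p,1-p)$. By Step 1, it contains every contact point in this interval. It is nonempty, since a continuous function is touched by a steep parabola at some interior point. As $\Phi=0$ on $Z$, Proposition \ref{key} gives, for all $x,\tilde x\in Z$ and $s,\tilde s\geq0$, a weight $a\in\cB$ with
$$
\pair{D}{1+a}\geq-\|D\|+\pair{D}{a}\geq0.
$$
Lemma \ref{extI}, with $\cA=1+\cB$, provides an Isaacs operator such that $IW=0$ on $Z$. By Lemma \ref{visc}, $W$ is a viscosity solution in $(p,1-p)$.

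{\bf (Step 4)}. We prove (iii). Let $w(t,x):=\chi(t)W(x)$, and let $Z\subset Q$ be its set of regular points, which contains $\{0\}\times\T$. The function $D^w$ is the function $D$ of Section 3, with $s\chi(t)$ and $\tilde s\chi(\tilde t)$ in place of $s$ and $\tilde s$. The corresponding $e_0$ is at most $C\varrho$. So Proposition \ref{key} gives \eqref{gluein} for all $z,\tilde z\in Z$ and $s,\tilde s\geq0$. By Lemmas \ref{glue} and \ref{extI}, there are $\eps>0$ and an Isaacs operator $I$ such that $u=u_0+\eps w$ satisfies $\p_tu=Iu$ on $Z$. By Step 1, all points outside $Z$ are wild for $u$. Lemma \ref{visc} shows that $u$ is a viscosity solution, and $u(0)=\varphi$ because $\chi(0)=0$. \qed

\section{Smooth nonlinearities: Proof of Theorem \ref{Blow}}

Let $1<\beta<\alpha<2$. To use only finitely many kernels, we need a function for which one scale dominates at each pair of points. Take $\phi\in C_c^\infty(1,2)$ with $\phi(y)=\cos8\pi y$ on $[\frac54,\frac32]$, and $\vartheta\in C_c^\infty([0,1))$ with $\vartheta(0)=1$ and $\vartheta'(0)=-1$. For $\zeta=(\tau,x)\in[0,\infty)\times\R$, write $|\zeta|:=|\tau|+|x|$ and define
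$$
V(\zeta):=\sum_{k\in\Z}b^{-k\beta}\vartheta(b^k\tau)\phi(b^kx),
$$
where $b\geq8$ is a new parameter. The $k$th term is supported in $\{1\leq b^k|\zeta|\leq3\}$, and $V(b\zeta)=b^\beta V(\zeta)$. Hence $V$ is $C^1$, it is smooth away from $0$, and $|\nabla^jV(\zeta)|\leq C_j|\zeta|^{\beta-j}$. As before, second differences are taken in $x$ only.

\begin{lemma}\label{finite}
For a suitable $b$, there is a finite bounded set $\cB$ of nonnegative weights such that, for all $\zeta,\tilde\zeta\neq0$, the function $D:=\delta V(\zeta,\cdot)-\delta V(\tilde\zeta,\cdot)$ satisfies $\max_{a\in\cB}\pair{D}{a}\geq\|D\|$. Moreover, $\|\delta V(\zeta,\cdot)\|\geq c|\zeta|^{\beta-\alpha}$.
\end{lemma}

\begin{proof}
Let $|\zeta|\leq\kappa<\frac14$ and $y\in[1,2]$. The terms with $k<0$ do not contribute to $\delta V(\zeta,y)$, and the sum of those with $k>0$ has $C^1$ norm $O(b^{1-\beta})$. Therefore
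$$
\delta V(\zeta,y)=\phi(y)+O(\kappa+b^{1-\beta}),\qquad \nabla_\zeta\delta V(\zeta,y)=(-\phi(y),\phi'(y))+O(\kappa+b^{1-\beta}),
$$
with constants independent of $\kappa$ and $b$. For $e\in\R^2$, the function $e\cdot(-\phi,\phi')$ runs on $[\frac54,\frac32]$ through a full period of a sinusoid of amplitude at least $|e|/2$. So we can fix $\kappa$ small and $b$ large such that, if $|\zeta|,|\tilde\zeta|\leq\kappa$, then each of the four inequalities
\begin{equation}\label{four}
\pm\delta V(\zeta,y)\geq\tfrac14,\qquad \pm D(y)\geq\tfrac18|\zeta-\tilde\zeta|
\end{equation}
holds on some subinterval of $[1,2]$ of length $\frac1{24}$. From now on, constants may depend on $\kappa$ and $b$. The last assertion of the lemma follows from \eqref{four} by scaling.

For arbitrary $\zeta,\tilde\zeta\neq0$, put $\rho:=\min(|\zeta|,|\tilde\zeta|)$ and $h:=\min(1,|\zeta-\tilde\zeta|/\rho)$. Using Taylor's formula for $y\leq|\zeta|/2$, and the bounds on $V$ and $\nabla V$ otherwise, we get
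\begin{equation}\label{dV}
|\delta V(\zeta,y)|+|\zeta|\,|\nabla_\zeta\delta V(\zeta,y)|\leq C\min(|\zeta|^{\beta-2}y^2,y^\beta).
\end{equation}
We use the first term if $h\geq\frac12$, and the second, along the segment from $\zeta$ to $\tilde\zeta$, if $h<\frac12$. This gives
\begin{equation}\label{Dup}
|D(y)|\leq Ch\min(\rho^{\beta-2}y^2,y^\beta),\qquad \|D\|\leq Ch\rho^{\beta-\alpha}.
\end{equation}

We claim that each of $D$ and $-D$ is at least $ch\rho^\beta$ on some subinterval of $[\rho/C,C\rho]$ of length $c\rho$. By symmetry, assume $\rho=|\tilde\zeta|$. The claim is invariant under dilation by powers of $b$. Let $R$ be a large constant. If $|\zeta|\geq R\rho$, dilate so that $\rho\in(\kappa/b,\kappa]$. By \eqref{dV}, $|\delta V(\zeta,\cdot)|\leq\frac18$ on $[1,2]$ once $R$ is large enough, and the claim follows from the first pair of inequalities in \eqref{four}, applied at $\tilde\zeta$. If $|\zeta|<R\rho$, dilate so that $|\zeta|\in(\kappa/b,\kappa]$. Then $\rho$ is comparable to $1$, and the claim follows from the second pair.

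Thus there is a fixed $\nu>0$ such that, for some integer $i$ with $|i\nu-\log\rho|\leq C$, we have $D\geq ch\rho^\beta$ on $[e^{i\nu},e^{(i+1)\nu}]$. Take a nonnegative $\omega\in C_c^\infty(0,1)$, $\omega\not\equiv0$, and a large integer $T$. Define
$$
a_i(y):=\sum_{n\in i+T\Z}\omega(\nu^{-1}\log y-n).
$$
There are only $T$ such weights. The term $n=i$ contributes at least $ch\rho^{\beta-\alpha}$ to $\pair{D}{a_i}$. The other terms are supported in $\{|\log(y/\rho)|\geq\nu T-C\}$. By \eqref{Dup}, their total contribution has absolute value at most
$$
C\big(e^{-(2-\alpha)\nu T}+e^{-(\alpha-\beta)\nu T}\big)h\rho^{\beta-\alpha}.
$$
For large $T$ we conclude that $\pair{D}{a_i}\geq c\|D\|$, and we let $\cB$ consist of the weights $a_i/c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Blow}]
By Lemma \ref{visc}, it suffices to work in dimension one.

{\bf (Step 1)}. Let $\tau(t):=\exp(-1/(\frac12-t))$ for $t<\frac12$, and $\tau(t):=0$ for $t\geq\frac12$. Define $w$ on $Q$ by
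$$
w(t,x):=\sum_{k\geq1}b^{-k\beta}\vartheta(b^k\tau(t))\phi(b^kx),\qquad |x|\leq\tfrac12.
$$
As $b\geq8$, its periodic extension equals $V(\tau(t),x)$ for $|x|\leq\frac34$. So $w$ is smooth on $Z:=Q\setminus S$, where $S:=[\frac12,1]\times\{0\}$. At points of $S$, we have $\delta w(z,y)=V(0,y)$ for small $y>0$. This function changes sign and satisfies $V(0,by)=b^\beta V(0,y)$. Hence these points are wild, and $\limsup_{y\to0}|y|^{-\beta}|\delta w(z,y)|>0$ there.

Next we check that $w$ is smooth in time. With $v=1/(\frac12-t)$, we have $\p_t=v^2\p_v$ and $\vartheta(b^k\tau(t))=\Theta(v-k\log b)$, where $\Theta(v):=\vartheta(e^{-v})$. All derivatives of $\Theta$ of positive order are $O(e^{-|v|})$. Therefore
$$
|\p_t^j\vartheta(b^k\tau(t))|\leq C_j(1+k)^{2j}.
$$
Since $\beta>1$, it follows that $\p_t^jw\in C^1(Q)$ for every $j$.

Consequently, $L_Kw$ is smooth on $Z$ for each admissible $K$. Indeed, near $(t_0,x_0)\in Z$, choose $\theta\in C_c^\infty(\R)$, equal to $1$ near $x_0$, such that $\theta w$ is smooth for $t$ near $t_0$. Then $L_K(\theta w)$ is smooth. So is the remainder $2\int(1-\theta(y))w(t,y)K(y-x)\dif y$, because the $x$-derivatives fall on $K$.

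{\bf (Step 2)}. Let $z,\tilde z\in Z$ and $s=\tilde s=1$. Choose representatives $x,\tilde x\in[-\frac58,\frac58]$ with $|x-\tilde x|\leq8|x-\tilde x|_\T$. Let $D$ be as in Lemma \ref{finite}, with $\zeta=(\tau(t),x)$ and $\tilde\zeta=(\tau(\tilde t),\tilde x)$. Then $D^w=D$ on $(0,\frac18]$. Since $|\zeta-\tilde\zeta|\leq C\varrho$, we also have $|D^w(y)|+|D(y)|\leq C\varrho(1+y)^{\beta-1}$ for all $y$. Hence $\|D^w-D\|\leq C\varrho$, and Lemma \ref{finite} gives \eqref{gluein} with a finite set $\cB$.

Let $\eps$ and $\cA=\{\hat a_1,\dots,\hat a_N\}$ be given by Lemma \ref{glue}, and put
$$
u:=u_0+\eps w,\qquad f:=\p_tu,\qquad q_j(z):=\pair{\delta u(z,\cdot)}{\hat a_j}.
$$
Since $|q(z)-q(\tilde z)|\leq C\|D^u\|$, estimate \eqref{glueout} implies \eqref{twoF}. If $\tilde z$ is fixed and $z$ approaches $S$, then $\|D^u\|\to\infty$ by the last assertion of Lemma \ref{finite}. As $f$ is bounded, \eqref{glueout} shows that $|q(z)|\to\infty$. So $q$ is proper, and Lemma \ref{extF} gives a smooth $F$ with $\p_tu=F(q)$ on $Z$. Replacing $F$ by $F-F(0)$ and $u$ by $u-F(0)t$, we obtain $F(0)=0$. The points of $S$ are wild, so Lemma \ref{visc} completes the proof.
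\end{proof}

\section{Stable kernels: Proof of Theorem \ref{Stable}}

By Lemma \ref{visc}, it suffices to work in $\R^8$. Let $P(X):=\tr X^3$ and $u(X):=|X|^{\beta-3}P(X)$. For $X\neq0$ and $\Theta$ in the unit sphere $\mathbb S^7$, define
$$
H(X,\Theta):=\int_0^\infty\delta u(X,r\Theta)r^{-1-\alpha}\dif r.
$$
The function $u$ is $C^1$, smooth away from $0$, and homogeneous of degree $\beta<\alpha$. By dominated convergence, $H$ and $\nabla_XH$ are continuous. Also, $H$ is even in $\Theta$ and homogeneous of degree $\beta-\alpha$ in $X$. For $K(y)=a(y/|y|)|y|^{-8-\alpha}$, we have
\begin{equation}\label{polar}
L_Ku(X)=\int_{\mathbb S^7}H(X,\Theta)a(\Theta)\dif\Theta.
\end{equation}
We use the variables $Y:=|X|^{\beta-\alpha-1}X$ and $\tilde Y:=|\tilde X|^{\beta-\alpha-1}\tilde X$, in which $H$ is homogeneous of degree one.

\begin{lemma}\label{cartan}
There is $c>0$ such that for all $X,\tilde X\neq0$,
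$$
\max_{\Theta\in\mathbb S^7}\big(H(X,\Theta)-H(\tilde X,\Theta)\big)\geq c|Y-\tilde Y|.
$$
\end{lemma}

\begin{proof}
Let $\nu:=(3-\beta)/2$. If $|X|=1$ and $\Theta\perp X$, then
$$
\delta u(X,r\Theta)=6r^2(1+r^2)^{-\nu}\tr(X\Theta^2)+2\big((1+r^2)^{-\nu}-1\big)P(X).
$$
Put $c_*:=\int_0^\infty r^{1-\alpha}(1+r^2)^{-\nu}\dif r=\frac12B(1-\frac\alpha2,\nu-1+\frac\alpha2)$. Integration by parts and the recursion for the beta function give
$$
\int_0^\infty\frac{(1+r^2)^{-\nu}-1}{r^{1+\alpha}}\dif r=-\frac{2\nu}{\alpha}\int_0^\infty\frac{r^{1-\alpha}\dif r}{(1+r^2)^{\nu+1}}=-\theta c_*,\qquad \theta:=\frac{1+\alpha-\beta}{\alpha}\in(0,1).
$$
By homogeneity, with $P_1(Y):=P(Y)/|Y|^2$,
\begin{equation}\label{Hperp}
H(X,\Theta)=c_*\big[6\tr(Y\Theta^2)-2\theta P_1(Y)\big]\quad\text{whenever }\Theta\perp X.
\end{equation}

Let $E:=Y-\tilde Y$ have eigenvalues $e_1\geq e_2\geq e_3$ and orthonormal eigenvectors $v_1,v_2,v_3$. Since $\tr E=0$, we have $-e_3\geq|E|/\sqrt6$. The matrices
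$$
\Theta=\tfrac1{\sqrt2}\big(\omega v_1v_2^*+\bar\omega v_2v_1^*\big),\qquad \omega\in\mathbb C,\quad|\omega|=1,
$$
form the unit circle of a real two-dimensional subspace orthogonal to $E$. So one of them is orthogonal to $Y$, and then also to $\tilde Y$. For this $\Theta$,
\begin{equation}\label{gain}
6\tr(E\Theta^2)=3(e_1+e_2)=3|e_3|.
\end{equation}

It remains to estimate $P_1(Y)-P_1(\tilde Y)$. At a matrix $U$ with $|U|=1$, the derivative of $P_1$ in the direction $E$ is $\tr(GE)$, where $G:=3U^2-2P(U)U$. Each eigenvalue $\mu$ of $U$ satisfies $\mu^3-\frac12\mu=\det U=\frac13P(U)$. The corresponding eigenvalue of $G$ is therefore $6\mu^2(1-\mu^2)\leq\frac32$. As $\tr G=3$, the matrix $\frac32\mathrm{Id}-G$ is nonnegative with trace $\frac32$. Hence
$$
\tr(GE)=-\tr\big((\tfrac32\mathrm{Id}-G)E\big)\leq\tfrac32|e_3|.
$$
The function $P_1$ is Lipschitz, and its gradient is homogeneous of degree zero. Integrating along the segment from $\tilde Y$ to $Y$, we get $P_1(Y)-P_1(\tilde Y)\leq\frac32|e_3|$. Together with \eqref{Hperp} and \eqref{gain}, this gives
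$$
H(X,\Theta)-H(\tilde X,\Theta)\geq3c_*(1-\theta)|e_3|\geq c|E|,
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Stable}]
The gradient of $H$ with respect to $Y$ is continuous and homogeneous of degree zero. So it is bounded, and continuous in $\Theta$ uniformly in $Y$. Consequently, the even functions
$$
\Theta\mapsto\frac{H(X,\Theta)-H(\tilde X,\Theta)}{|Y-\tilde Y|},\qquad X\neq\tilde X,
$$
are uniformly bounded and equicontinuous. By Lemma \ref{cartan}, each has maximum at least $c$. Choose a sufficiently fine finite net $\Theta_1,\dots,\Theta_N$ in $\mathbb S^7$. Let $a_j$ be a smooth, even, strictly positive probability density with almost all its mass close to $\pm\Theta_j$. Let $K_j$ be the corresponding homogeneous kernels, and put $q_j:=L_{K_j}u$. By \eqref{polar},
\begin{equation}\label{last}
\max_j\big(q_j(X)-q_j(\tilde X)\big)\geq\tfrac c2|Y-\tilde Y|,\qquad |q(X)-q(\tilde X)|\leq C|Y-\tilde Y|.
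\end{equation}

Let $Z:=\{0<|X|\leq1\}$, which corresponds to $\{|Y|\geq1\}$. On this set $|X-\tilde X|\leq C|Y-\tilde Y|$, so \eqref{twoF} holds with $f=0$. The map $q$ is smooth on $Z$, by the cutoff argument of Section 5. It is proper by \eqref{last}, since $|Y|\to\infty$ as $X\to0$. Lemma \ref{extF} gives a smooth $F$ with $F(q)=0$ on $Z$. Since $q(-X)=-q(X)$, we may replace $F(v)$ by $\frac12(F(v)-F(-v))$, so that $F(0)=0$.

Finally, $\nabla u(0)=0$, and $u$ changes sign and is homogeneous of degree $\beta<2$. So the origin is not a contact point, and Lemma \ref{visc} finishes the proof.
\end{proof}

\end{document}
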